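\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\1{{\bf 1}}
\def\vep{\varepsilon}
\def\pa{\partial}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\newcommand{\step}[2]{\medskip\noindent{\it -- Step #1: #2.}\medskip}

\begin{document}

\title{On the Sharp Regularity of Optimal Transports from Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the optimal transport from a bounded Lipschitz domain in $\R^n$ onto a bounded convex domain, with positive Lipschitz densities, is $1/n$-H\"older continuous up to the boundary, and that its differential lies in weak $L^{n/(n-1)}$.
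Both exponents are sharp, and neither depends on the Lipschitz constant of the domain.
The H\"older estimate persists for source densities that vanish, provided their $(n-1)$-th root is Lipschitz.
In the plane, the exponent $1/2$ is already attained by arbitrarily small Lipschitz perturbations of a square.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ and $g$ be densities of equal mass on bounded, open sets $X$ and $Y$ in $\R^n$, $n \geq 2$.
By Brenier's theorem \cite{B}, the map that carries $f$ to $g$ at least quadratic cost is the gradient of a convex function $u$, and
\begin{equation}
\label{eqn: MA}
g(\nabla u)\det D^2u = f.
\end{equation}
The map $\nabla u$ can be discontinuous when $Y$ is not convex.
When $Y$ is convex, Caffarelli \cite{C1} proved that it is regular inside $X$, whatever the shape of $X$.
Regularity up to $\pa X$ is a different matter, and the known results depend strongly on that shape.
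We list them for a convex target and constant densities.

If $X$ is convex:
\begin{itemize}
\item[-] $u \in C^{1,\alpha}(\overline X)$ for some $\alpha > 0$ (\cite{C2}), and $u \in C^{2,\alpha}(\overline X)$ when both boundaries are regular enough (\cite{C3,CLW}).
\item[-] $u \in C^{1,\alpha}(\overline X) \cap W^{2,p}(X)$ for all $\alpha < 1$ and $p < \infty$ (\cite{SY} for $n = 2$ and \cite{CT} in general).
\end{itemize}
If $X$ is a convex set with finitely many convex holes:
\begin{itemize}
\item[-] $u \in C^{1,\alpha}(\overline X)$ for some $\alpha > 0$ (Andriyanova and Chen \cite{AC}).
\item[-] For $n = 2$, under further conditions on the holes, $u \in C^{1,1/2}(\overline X) \cap W^{2,p}(X)$ for all $p < 2$, which is sharp (Mooney and Rakshit \cite{MR}).
\end{itemize}
If $X$ is a non-convex polygon:
\begin{itemize}
\item[-] $u \in W^{2,1+\vep}(X)$ for some $\vep > 0$ (Hu and Li \cite{HL}).
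\end{itemize}
For an arbitrary planar $X$, one still has $u \in C^1$ (\cite{FL}).
These results leave open the optimal global regularity of $u$ for a general non-convex source, even a smooth one, and even in the plane.

We determine it here in all dimensions.
If $X$ is any bounded Lipschitz domain, $Y$ is convex, and the densities are Lipschitz and bounded away from zero, then
\[
u \in C^{1,1/n}(\overline X) \qquad\text{and}\qquad |\{x \in X : |D^2u(x)| > \lambda\}| \leq C\lambda^{-\frac{n}{n-1}}.
\]
In particular, $u \in W^{2,p}(X)$ for every $p < n/(n-1)$.
These are Theorems~\ref{thm: holder} and \ref{thm: sobolev}.
A spherical shell shows that neither exponent can be improved.

Our starting point is Jhaveri's proof \cite{J} that an arbitrarily shallow notch in a square target tears the optimal transport.
He studies the inverse map, which goes from the notched domain onto the convex one.
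After a partial Legendre transform, a first derivative of its potential is harmonic, and he compares this derivative with an explicit barrier built from $\Re(z\log z)$.
The direction of the notch matters in this argument, but its depth does not.

We use the same plan, a barrier for one first derivative, to prove regularity.
In dimension $n$, the derivative $\pa_eu$ solves the linearized equation inside $X$.
If $\pa X$ is a graph in the direction $e$, then $\pa_eu$ is a supersolution across $\pa X$, however steep the graph.
Our barrier is a power of the solution itself, $(u-\ell)^{1/(n+1)}$, with $\ell$ a supporting plane.
The argument needs no doubling property and no lower bound on $f$.
So it also gives a $C^{1,1/n}$ estimate for the degenerate Monge--Amp\`ere equation when $f^{1/(n-1)}$ is Lipschitz (Theorem~\ref{thm: degenerate}).
This is a first order counterpart of the $C^{1,1}$ estimates of Guan \cite{G} and Guan, Trudinger, and Wang \cite{GTW}, which assume $f^{1/(n-1)} \in C^{1,1}$.

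Section~2 contains the H\"older estimate.
In Section~3, we deduce the Sobolev estimate by averaging $u$ with its translates.
In Section~4, we return to the example of \cite{J} and show that the planar exponent $1/2$ does not improve as the Lipschitz constant tends to zero.

\section{H\"older Regularity}

A radial example shows what can be hoped for.
The optimal transport from the shell $\{1 < |x| < 2^{1/n}\}$ onto the unit ball, both with density $1$, is
\begin{equation}
\label{eqn: shell}
\nabla u(x) = (|x|^n-1)^{1/n}\frac{x}{|x|}.
\end{equation}
It collapses the inner sphere to a point, and it is not H\"older continuous with any exponent larger than $1/n$.
We will see that no Lipschitz domain does worse.

\subsection{Lipschitz Domains}

We work under the following assumption.
\begin{itemize}
\item[(A)] $X$ is a bounded Lipschitz domain, and $Y$ is bounded, open, and convex.
The density $g$ is Lipschitz and bounded away from zero on $Y$.
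The density $f$ has the form $f = \1_X h^{n-1}$, with $h \geq 0$ Lipschitz on $\R^n$, and $\int_X f = \int_Y g$.
\end{itemize}
Every $f$ that is Lipschitz and bounded away from zero on $X$ has this form.
Taking $X$ to be a large ball, so does every compactly supported density with Lipschitz $(n-1)$-th root, whatever its support.

Extend $g$ to a Lipschitz function on $\R^n$ with the same upper and lower bounds.
Let $v$ be the convex potential on $Y$ of the optimal transport from $g\1_Y$ to $f$, and set
\begin{equation}
\label{eqn: u}
u(x) := \sup_{y \in Y}\,\{x\cdot y - v(y)\}, \qquad x \in \R^n.
\end{equation}
Then $\nabla u$ is the optimal transport from $f$ to $g\1_Y$.
Since $Y$ is convex, $\pa u(\R^n) \subset \overline Y$.
For $y \in Y$, we have $y \in \pa u(x)$ if and only if $x \in \pa v(y)$.
Therefore,
\begin{equation}
\label{eqn: alexandrov}
\int_{\pa u(E)} g = \int_E f \qquad\text{for every Borel set } E.
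\end{equation}
A convex function satisfying \eqref{eqn: alexandrov} will be called an Alexandrov solution of \eqref{eqn: MA}.

\begin{theorem}
\label{thm: holder}
Assume {\rm (A)}. Then $u \in C^{1,1/n}_{\rm loc}(\R^n)$.
In particular, the optimal transport from $f$ to $g$ belongs to $C^{0,1/n}(\overline X)$.
\end{theorem}

\begin{proof}
We apply Theorem~\ref{thm: degenerate} below with $\Omega = \R^n$.
Near a point of $\pa X$, the set $X$ is the subgraph of a Lipschitz function, so $\1_X$ is nonincreasing along an open cone of directions.
Near any other point, $\1_X$ is constant.
Thus $f$ is admissible.
The function $u$ is Lipschitz, and $u(x) - y\cdot x \to \infty$ as $|x| \to \infty$ for each $y \in Y$.
Hence every point lies in a bounded set of the form $\{u < \ell\}$ with $\ell$ affine.
\end{proof}

\subsection{Degenerate Equations}

\begin{definition}
A function $f \geq 0$ on an open set $\Omega$ is \emph{admissible} if every point of $\Omega$ is the center of a ball in which $f = m\,h^{n-1}$, where $h \geq 0$ is Lipschitz and $m \geq 0$ is bounded and nonincreasing along each of $n$ linearly independent unit vectors $e_1,\dots,e_n$.
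These vectors may depend on the ball.
\end{definition}

\begin{theorem}
\label{thm: degenerate}
Let $\Omega \subset \R^n$ be open and convex, $f$ be admissible in $\Omega$, and $g$ be Lipschitz on $\R^n$ and bounded between two positive constants.
Let $u$ be a Lipschitz Alexandrov solution of \eqref{eqn: MA} in $\Omega$.
If every point of $\Omega$ lies in a set $\{u < \ell\} \Subset \Omega$ with $\ell$ affine, then $u \in C^{1,1/n}_{\rm loc}(\Omega)$.
\end{theorem}

Below, $C$ and $c$ denote positive constants whose values are allowed to vary.
A supporting plane of $u$ at $x$ is an affine function $\ell \leq u$ with $\ell(x) = u(x)$.

The cutoff in Step 1 is modeled on Pogorelov's interior estimate \cite{P}, and the use of the $(n-1)$-th root follows \cite{G}.
The choice of a point in Step 2 is a variant of the extremal point argument of \cite{C0}.

\begin{proof}
We first treat smooth solutions, and then we show that $u$ has no singular points.

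\step{1}{A maximum principle}

\begin{lemma}
\label{lem: max}
Let $B = B_r(x_0)$ with $r \leq 1/2$, and let $e$ be a unit vector.
Suppose that $U \in C^\infty(\overline B)$ satisfies
\[
D^2U > 0 \qquad\text{and}\qquad g(\nabla U)\det D^2U = m\,h^{n-1},
\]
where $g$, $m$, and $h$ are smooth and positive and $\pa_em \leq 0$.
Given affine functions $\ell$ and $\ell_1$, set
\[
\phi := U - \ell, \qquad w := -\pa_e\phi, \qquad \eta := \ell_1 - U, \qquad\text{and}\qquad b := (\nabla\log g)(\nabla U).
\]
Assume that $\phi > 0$ on $\overline B$, that $m$, $|\nabla h|$, $1/g$, $|b|$, $\phi$, $|\nabla\phi|$, $|\eta|$, and $|\nabla\eta|$ are at most $\Lambda$, and that
\begin{equation}
\label{eqn: drift}
\sigma := |b||\nabla\phi| \leq k - n - 1 + A\phi^\theta \quad\text{in } B
\end{equation}
for some $k \geq n+1$, $A \geq 0$, and $\theta \in (0,1]$.
Then,
\[
\sup_B \frac{\eta_+^2w_+^k}{\phi} \leq C\bigg(1 + \sup_{\pa B}\frac{\eta_+^2w_+^k}{\phi}\bigg), \qquad C = C(n,k,A,\theta,\Lambda).
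\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem: max}]
On $\{\eta > 0,\ w > 0\}$, define $Q := F(w) + G(\phi) + \Xi$, where
\[
F(w) := k\log w + w, \qquad G(\phi) := -\log\phi + \frac1\theta\log(1 + A\phi^\theta), \qquad \Xi := 2\log\eta + \frac12|x-x_0|^2.
\]
The function $\exp Q$, extended by zero, is continuous on $\overline B$ and comparable to $\eta_+^2w_+^k/\phi$.
So it suffices to bound $\eta^2w^k/\phi$ at an interior maximum point of $Q$.
All computations below are made at such a point.
Note that
\[
G' = -\mu \quad\text{and}\quad G'' = (1+\kappa)\mu^2, \qquad\text{with}\qquad \mu := \frac{1}{\phi + A\phi^{1+\theta}} \quad\text{and}\quad \kappa := A(1+\theta)\phi^\theta.
\]

Write $(U^{ij}) := (D^2U)^{-1}$, and set
\[
\cL := U^{ij}\pa_{ij} + b\cdot\nabla, \qquad \|\xi\|^2 := U^{ij}\xi_i\xi_j, \qquad a := \pa_{ee}U, \qquad\text{and}\qquad \cT := \sum_i U^{ii}.
\]
The largest eigenvalue of $D^2U$ is at least $a$, so the product of the other $n-1$ is at most $Ch^{n-1}/a$.
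By the inequality of arithmetic and geometric means, $1/h \leq C\cT a^{-1/(n-1)}$.
Differentiating the logarithm of the equation in the direction $e$ gives
\begin{equation}
\label{eqn: Lw}
\cL w = -\frac{\pa_em}{m} - (n-1)\frac{\pa_eh}{h} \geq -C\cT a^{-1/(n-1)}.
\end{equation}
Only the sign of $\pa_em$ has been used.
Also, $\cL\phi \leq n + \sigma$ and $\cL\eta \geq -C$.
Since $r \leq 1/2$,
\[
\|\nabla\Xi\|^2 \geq \frac{2\|\nabla\eta\|^2}{\eta^2} - \|x-x_0\|^2 \geq \frac{2\|\nabla\eta\|^2}{\eta^2} - \frac{\cT}{4},
\]
and hence
\begin{equation}
\label{eqn: LXi}
\cL\Xi + \|\nabla\Xi\|^2 \geq \frac{\cT}{2} - \frac C\eta \qquad\text{and}\qquad |\pa_e\Xi| \leq \frac C\eta.
\end{equation}

The condition $\nabla Q = 0$ reads $\mu\nabla\phi = F'\nabla w + \nabla\Xi$.
We take its $e$-component and its norm.
As $\nabla w = -D^2U\,e$ and $\pa_e\phi = -w$, we obtain
\begin{equation}
\label{eqn: first order}
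\mu = \frac{F'a - \pa_e\Xi}{w} \qquad\text{and}\qquad \mu^2\|\nabla\phi\|^2 = (F')^2a - 2F'\pa_e\Xi + \|\nabla\Xi\|^2.
\end{equation}
Moreover,
\[
0 \geq \cL Q = F'\cL w + F''a - \mu\cL\phi + (1+\kappa)\mu^2\|\nabla\phi\|^2 + \cL\Xi.
\]
Insert \eqref{eqn: Lw}--\eqref{eqn: first order}, and use that $w$, $\kappa$, and $\sigma$ are bounded and $F' = (k+w)/w \leq C/w$.
This yields
\[
0 \geq a\bigg[F'' + (1+\kappa)(F')^2 - (n+\sigma)\frac{F'}{w}\bigg] - \frac{C}{\eta w} + \cT\bigg(\frac12 - \frac{C}{w\,a^{1/(n-1)}}\bigg).
\]
By \eqref{eqn: drift}, $(1+\kappa)k - n - \sigma \geq 1$.
So the square bracket equals
\[
\frac{(k+w)\big((1+\kappa)(k+w) - n - \sigma\big) - k}{w^2} \geq \frac{(k+w)(1+w) - k}{w^2} \geq \frac1w.
\]
It follows that either $aw^{n-1} \leq C$ or $a \leq C/\eta$.
In both cases, $\eta\,a\,w^{n-1} \leq C$.
The first identity in \eqref{eqn: first order} now gives
\[
\frac{\eta w^{n+1}}{\phi} \leq C\eta w^{n+1}\mu \leq C(\eta\,a\,w^{n-1} + w^n) \leq C.
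\]
Since $\eta$ and $w$ are bounded and $k \geq n+1$, the lemma follows.
\end{proof}

\step{2}{Choosing a singular point}

For $k \geq n+1$, put $\alpha := 1/(k-1)$, and let $\Sigma_k$ be the set of points of $\Omega$ that have no neighborhood in which $u$ is $C^{1,\alpha}$.
It is relatively closed.
If $K \subset \Omega\setminus\Sigma_k$ is compact, then
\begin{equation}
\label{eqn: good}
|\nabla u - \nabla\ell|^k \leq C(u-\ell) \quad\text{on } K \text{ for every supporting plane } \ell,
\end{equation}
with $C$ independent of $\ell$.
Indeed, let $x \in K$ and $\xi := \nabla u(x) - \nabla\ell$, a bounded vector.
For small $z$, we have $0 \leq (u-\ell)(x) + \xi\cdot z + C|z|^{1+\alpha}$, and we take $z$ opposite to $\xi$ with $|z| = c|\xi|^{1/\alpha}$.

Let $L$ and $L_0$ be the Lipschitz constants of $u$ and $\log g$, and set $k_0 := n + 1 + L_0(2L+1)$.
We will show that $\Sigma_k = \emptyset$ in each of two cases:
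\begin{itemize}
\item[(a)] $k = k_0$;
\item[(b)] $k = n+1$, given that $\Sigma_{k_0} = \emptyset$.
\end{itemize}
Together, they prove the theorem.

Suppose that $\Sigma_k$ meets $S = \{u < \ell_0\} \Subset \Omega$.
For small $\vep > 0$, the maximum of $\ell_0 - u + \vep|x|^2$ over $\Sigma_k \cap \overline S$ is attained at a point $x_0 \in \Sigma_k \cap S$.
Since $|x|^2 - |x-x_0|^2$ is affine, there is an affine function $\tilde\ell$ such that
\[
\tilde\ell(x_0) = u(x_0) \qquad\text{and}\qquad \tilde\ell - u \leq -\vep|x-x_0|^2 \quad\text{on } \Sigma_k \cap S.
\]
From now on, balls in $\Omega$ are centered at $x_0$.
Fix $r \leq 1/2$ such that $B_{4r} \Subset S$ and $f = mh^{n-1}$ in $B_{4r}$, as in the definition of admissibility.
With $\ell_1 := \tilde\ell + \vep r^2/2$, we have $\ell_1(x_0) > u(x_0)$, while the compact set
\[
\Gamma := \pa B_r \cap \{\ell_1 - u \geq -\vep r^2/4\}
\]
is disjoint from $\Sigma_k$.

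\step{3}{Smooth approximations}

Let $Z := \{|y| < L+1\}$, and define
\[
V(y) := \max_{x \in \overline B_{3r}}\{x\cdot y - u(x)\} \qquad\text{and}\qquad \nu := (\nabla V)_\#(g\1_Z).
\]
The measure $\nu$ is supported in $\overline B_{3r}$.
By \eqref{eqn: alexandrov}, it has density $f$ in $B_{3r}$.
Also, $u(x) = \sup_{y \in Z}\{x\cdot y - V(y)\}$ in $B_{3r}$.

Let $\rho_j$ be standard mollifiers, and let $0 \leq \chi \leq 1$ be a smooth function supported in $B_{5r/2}$ and equal to $1$ on $B_{2r}$.
For large $j$, set
\[
g_j := \exp(\rho_j * \log g), \qquad m_j := \rho_j * m + 1/j, \qquad h_j := \rho_j * h + 1/j,
\]
and
\[
f_j := c_j\big[\chi\,m_jh_j^{n-1} + (1-\chi)(\rho_j * \nu + 1/j)\big]\1_{B_{4r}},
\]
where $c_j$ is chosen so that $\int f_j = \int_Z g_j$.
Then $c_j \to 1$ and $f_j \to \nu$ weakly.
Moreover, $\pa_{e_i}m_j \leq 0$ in $B_{2r}$, and $m_j$ and $|\nabla h_j|$ are uniformly bounded there.

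Let $u_j$ be a convex potential of the optimal transport from $f_j$ to $g_j\1_Z$.
By \cite{C1} and Schauder theory, $u_j$ is smooth in $B_{4r}$, $D^2u_j > 0$, and
\[
g_j(\nabla u_j)\det D^2u_j = c_jm_jh_j^{n-1} \quad\text{in } B_{2r}.
\]
The Legendre transforms of the $u_j$ are equi-Lipschitz on $Z$.
By the stability of optimal transports \cite{B}, they converge to $V$ uniformly on $Z$ after adding constants.
Hence $u_j \to u$ uniformly on $B_{3r}$.
By convexity, $\nabla u_j \to \nabla u$ wherever $u$ is differentiable, and locally uniformly on open sets where $u$ is $C^1$.

\step{4}{The estimate near $x_0$}

Let $\ell$ be a supporting plane of $u$ at some point of $B_r$, let $\delta \in (0,1)$, and let $e \in \{e_1,\dots,e_n\}$.
We apply Lemma~\ref{lem: max} in $B_r$ to $U = u_j$, with
\[
\phi = u_j - \ell + \delta \qquad\text{and}\qquad \eta = \ell_1 - u_j.
\]
Here $j$ is large, depending on $\ell$ and $\delta$.
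None of the constants below depends on $\ell$, $\delta$, or $j$.

We have $\phi > 0$, $|b| \leq L_0$, and $|\nabla\phi| \leq 2L+1$.
In case (a), \eqref{eqn: drift} therefore holds with $A = 0$ and $\theta = 1$.
In case (b), \eqref{eqn: good} holds on $\overline B_r$ with exponent $k_0$.
Since $\delta > 0$, uniform convergence gives $|\nabla\phi|^{k_0} \leq C\phi$ in $B_r$.
So \eqref{eqn: drift} holds with $\theta = 1/k_0$ and a fixed $A$.

In either case, $\pa B_r \cap \{\eta > 0\} \subset \Gamma$.
On $\Gamma$, \eqref{eqn: good} and uniform convergence give $|\nabla\phi|^k \leq C\phi$.
The lemma now shows that $\eta_+^2w_+^k \leq C\phi$ in $B_r$.
Choose $s \in (0,r)$ such that $\ell_1 > u$ on $\overline B_s$.
Letting $j \to \infty$ and then $\delta \to 0$, we find that
\begin{equation}
\label{eqn: barrier}
-\pa_e(u-\ell) \leq C(u-\ell)^{1/k} \quad\text{a.e. in } B_s.
\end{equation}

\step{5}{Conclusion}

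By \eqref{eqn: barrier}, the Lipschitz function $(u-\ell+\delta)^{1-1/k}$ grows at most at the rate $C$ in the direction $-e$, for every $\delta > 0$.
Write $\ell_x$ for any supporting plane at $x$.
Since $1 - 1/k = 1/(1+\alpha)$,
\[
(u-\ell_x)(x-te) \leq Ct^{1+\alpha} \qquad\text{for } x \in B_{s/2} \text{ and } 0 < t < s/2.
\]
Convexity gives the opposite direction.
If $x \in B_{s/4}$, $0 < t < s/4$, and $x' := x + te$, then
\[
(u-\ell_x)(x+te) \leq t\,\pa_e(\ell_{x'} - \ell_x) \leq (u-\ell_{x'})(x'-2te) \leq Ct^{1+\alpha}.
\]
The convex hull of the points $x \pm te_i$ contains $B_{ct}(x)$.
Thus $0 \leq (u-\ell_x)(x+z) \leq C|z|^{1+\alpha}$ for all $x$ near $x_0$ and all small $z$.
This means that $u$ is $C^{1,\alpha}$ near $x_0$, contradicting $x_0 \in \Sigma_k$.
\end{proof}

\begin{remark}
Theorem~\ref{thm: degenerate} also applies outside optimal transportation.
Let $f^{1/(n-1)}$ be locally Lipschitz in a bounded, convex domain $\Omega$.
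The Alexandrov solution of $\det D^2u = f$ with $u = 0$ on $\pa\Omega$ belongs to $C^{1,1/n}_{\rm loc}(\Omega)$, as one sees by applying the theorem in the sets $\{u < -\vep\}$.
Likewise, let $K \subset \R^{n+1}$ be a convex body whose surface area measure has a density with Lipschitz $(n-1)$-th root.
The restriction of its support function to any tangent hyperplane of $\mathbb S^n$ satisfies the hypotheses of the theorem, with $g = 1$.
So the support function belongs to $C^{1,1/n}(\mathbb S^n)$, and $K$ is strictly convex.
\end{remark}

\section{Sobolev Regularity}

We turn to second derivatives.
In the example \eqref{eqn: shell}, $|D^2u|$ is comparable to $(|x|-1)^{-(n-1)/n}$ near the inner sphere.
So $D^2u$ belongs to weak $L^{n/(n-1)}$, but not to $L^{n/(n-1)}$.
Once again, the shell is the worst case.
In this section, $D^2u$ is the Hessian in the sense of Alexandrov, which exists almost everywhere.

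\begin{theorem}
\label{thm: sobolev}
Assume {\rm (A)}. There is a constant $C$ such that
\[
\int_{\{|D^2u| > \lambda\}} f \leq C\lambda^{-\frac{n}{n-1}} \qquad\text{for all } \lambda > 0.
\]
If $f$ is bounded away from zero on $X$, then $u \in W^{2,p}(X)$ for every $p < n/(n-1)$.
\end{theorem}

\begin{proof}
A bounded Lipschitz domain has finite perimeter, so $f \in BV(\R^n)$.
The inequality follows from Theorem~\ref{thm: holder} and Proposition~\ref{prop: upgrade} with $\alpha = 1/n$.
If $f$ is bounded away from zero on $X$, then $u \in C^2(X)$ by \cite{C1}, and the second assertion follows by integrating in $\lambda$.
\end{proof}

The next proposition converts any global H\"older estimate into a Sobolev estimate.
It rests on the strict concavity of $\log\det$.
This concavity also underlies displacement convexity \cite{M} and Kolesnikov's Sobolev estimates for uniformly log-concave targets \cite{K}.

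\begin{proposition}
\label{prop: upgrade}
Let $Y$ and $g$ be as in {\rm (A)}, and let $f \in BV(\R^n)$ be a bounded, compactly supported density of the same mass.
If the potential \eqref{eqn: u} belongs to $C^{1,\alpha}_{\rm loc}(\R^n)$ for some $\alpha \in (0,1)$, then
\[
\int_{\{|D^2u| > \lambda\}} f \leq C\lambda^{-\frac{1}{1-\alpha}} \qquad\text{for all } \lambda > 0.
\]
\end{proposition}

\begin{proof}
Fix a unit vector $e$.
We claim that, for $|z| \leq 1$,
\begin{equation}
\label{eqn: slow}
\int_{E_z} f \leq C|z|, \qquad\text{where}\qquad E_z := \Big\{x : \pa_{ee}u(x+z) < \frac{1}{16}\pa_{ee}u(x)\Big\}.
\end{equation}

Write $u^z := u(\cdot+z)$, $f^z := f(\cdot+z)$, and $\hat f := \min\{f,f^z\}$.
The function $\bar u := (u+u^z)/2$ is convex, and its gradient takes values in $\overline Y$, because $Y$ is convex.
This gradient is injective on the set where $D^2\bar u > 0$.
So, by the area formula,
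\begin{equation}
\label{eqn: mass}
\int_{\R^n} g(\nabla\bar u)\det D^2\bar u \leq \int_Y g = \int_{\R^n} f.
\end{equation}
The equation \eqref{eqn: MA} holds almost everywhere on $\{f > 0\}$ (see \cite{M}).
Hence, almost everywhere on $\{\hat f > 0\}$, the matrices $D^2u$ and $D^2u^z$ are positive definite.
If $\gamma_1,\dots,\gamma_n > 0$ are the eigenvalues of $(D^2u)^{-1}D^2u^z$, then
\[
g(\nabla\bar u)\det D^2\bar u = \sqrt{ff^z}\,R\,\Phi,
\]
where
\[
R := \frac{g(\nabla\bar u)}{\sqrt{g(\nabla u)g(\nabla u^z)}} \qquad\text{and}\qquad \Phi := \prod_{i=1}^n\frac{\gamma_i^{1/2} + \gamma_i^{-1/2}}{2}.
\]
Each factor of $\Phi$ is at least $1$.
Our assumptions on $g$ give both $R \geq c$ and $R \geq 1 - C|\nabla u^z - \nabla u|$.
Thus, \eqref{eqn: mass} implies that
\[
c\int\hat f\,(\Phi-1) \leq \int f - \int\hat fR \leq \int|f^z - f| + C\int f\,|\nabla u^z - \nabla u| \leq C|z|.
\]
In the last inequality, we used that $f \in BV(\R^n)$ and $\nabla u \in BV_{\rm loc}(\R^n)$.
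On $E_z \cap \{\hat f > 0\}$, some $\gamma_i$ is less than $1/16$, and so $\Phi > 2$.
Since $f \leq \hat f + |f^z - f|$, this proves \eqref{eqn: slow}.

Next, by the H\"older continuity of $\nabla u$, there is a constant $H$ such that, for $0 < t \leq 1$ and almost every $x$ in the support of $f$,
\[
\int_0^t\pa_{ee}u(x+se)\,ds \leq \pa_eu(x+te) - \pa_eu(x) \leq Ht^\alpha.
\]
Given $\lambda \geq 32H$, take $t := (32H/\lambda)^{1/(1-\alpha)}$.
By Chebyshev's inequality, $\pa_{ee}u(x+se) < \lambda/16$ for a set of $s \in (0,t)$ of measure at least $t/2$.
If $\pa_{ee}u(x) > \lambda$, then $x \in E_{se}$ for all of these $s$.
Fubini's theorem and \eqref{eqn: slow} now give
\[
\frac t2\int_{\{\pa_{ee}u > \lambda\}} f \leq \int_0^t\int_{E_{se}} f\,dx\,ds \leq Ct^2.
\]
Hence $\int_{\{\pa_{ee}u > \lambda\}} f \leq C\lambda^{-1/(1-\alpha)}$, a bound that is trivial for $\lambda < 32H$.
Since $|D^2u| \leq \Delta u$, we conclude by letting $e$ range over the coordinate directions.
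\end{proof}

\begin{remark}
For $n \geq 3$, even continuity up to the boundary requires some condition on $X$.
Pogorelov's solution $v(y) = |y'|^{2-2/n}\omega(y_n)$ of $\det D^2v = 1$ (see \cite{P}) is defined in a small ball $Y$ about the origin.
Its gradient sends the axis $\{y' = 0\}$ to the origin and is a diffeomorphism elsewhere.
The optimal transport from $X := \nabla v(Y\setminus\{y' = 0\})$ onto $Y$ has no continuous extension to $0 \in \pa X$.
On the other hand, we do not know whether Theorems~\ref{thm: holder} and \ref{thm: sobolev} hold for positive densities that are only H\"older continuous.
\end{remark}

\section{Sharpness Near the Identity Map}

The shell is far from convex, and one might expect better exponents when $X$ is a small Lipschitz perturbation of $Y$.
In the plane, the instability found in \cite{J} rules this out.

Fix a small $\vep > 0$, and let $Y := (0,4)\times(-2,2)$.
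For $\tau \geq 0$, set
\[
\psi_\tau(s) := \vep\big(\sqrt{1+\tau^2} - \sqrt{s^2+\tau^2}\big)_+ \qquad\text{and}\qquad X_\tau := \{|x_2| < 2,\ \psi_\tau(x_2) < x_1 < a_\tau\},
\]
where $a_\tau = 4 + O(\vep)$ is chosen so that $|X_\tau| = |Y|$.
The function $\psi_\tau$ is $\vep$-Lipschitz.
Let $u_\tau$ and $v_\tau$ be the potentials in \eqref{eqn: u} for $f = \1_{X_\tau}$ and $g = 1$.
The set $X_0$ is the notched rectangle in the proof of \cite[Theorem~2.1]{J}, where it is shown that $v_0$ fails to be differentiable at some point $y_0 \in Y$.

\begin{theorem}
\label{thm: sharp}
For all sufficiently small $\tau > 0$, the optimal transport from $X_\tau$ onto $Y$ belongs to $C^{0,1/2}(\overline X_\tau)$, but not to $C^{0,\beta}(\overline X_\tau)$ for any $\beta > 1/2$.
\end{theorem}

\begin{proof}
Theorem~\ref{thm: holder} gives the first assertion, and it shows that $u_\tau \in C^1(\R^2)$.
For $q \in \R^2$, let $F(q) := \{\nabla u_\tau = \nabla u_\tau(q)\}$.
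These closed, convex sets partition the plane.
If $\nabla u_\tau(q) \in \pa Y$, then $F(q)$ contains a ray in the direction of an outer normal to $Y$.
If $\nabla u_\tau(q) \in Y$, then $F(q)$ is a subdifferential of $v_\tau$, and so it is the convex hull of $F(q) \cap \overline X_\tau$.

We will use the following standard estimate.
If $\Pi$ is a parallelogram whose concentric half $\frac12\Pi$ lies in $\overline X_\tau$, and $\ell$ is a supporting plane of $u_\tau$, then
\begin{equation}
\label{eqn: area}
|\Pi| \leq C\max_\Pi\,(u_\tau - \ell).
\end{equation}
Indeed, after an area preserving affine map, $\Pi$ is a square.
If $M$ denotes the maximum, then $|\nabla(u_\tau-\ell)| \leq CM|\Pi|^{-1/2}$ on $\frac12\Pi$.
Hence $|\Pi|/4 = |\nabla u_\tau(\frac12\Pi)| \leq CM^2/|\Pi|$.

\step{1}{The tear survives}

We have $\nabla u_0 = y_0$ on a nontrivial segment.
Suppose this segment lies in the polygon $\overline X_0$.
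Then a fixed part of it is a side of a rectangle in $\overline X_0$ of arbitrarily small width $d$.
Theorem~\ref{thm: holder} and \eqref{eqn: area} give $d \leq Cd^{3/2}$, which is absurd.
So there is a point $q \notin \overline X_0$ with $\nabla u_0(q) \in Y$.

By stability, $u_\tau \to u_0$ uniformly as $\tau \to 0$, up to constants.
Hence $q \notin \overline X_\tau$ and $\nabla u_\tau(q) \in Y$ for small $\tau > 0$.
Fix such a $\tau$, and consider the smooth, strictly concave arc
\[
\Gamma := \{(\psi_\tau(s),s) : |s| \leq 1\}.
\]
Call a chord of $\Gamma$ \emph{flat} if $\nabla u_\tau$ is constant on it.
The point $q$ lies in the convex hull of $F(q) \cap \overline X_\tau$.
So it lies in the notch, and $F(q)$ contains segments from $q$ to $\overline X_\tau$ in two different directions.
They first meet $\overline X_\tau$ at two distinct points of $\Gamma$.
Thus a flat chord exists.

\step{2}{There are arbitrarily short flat chords}

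Measure a chord by the length of its projection onto the $x_2$-axis.
Limits of flat chords are flat, so if the claim failed, there would be a shortest flat chord $I$.
Let $D$ be the open region between $I$ and $\Gamma$.
The gradient $\nabla u_\tau$ is not constant on $D$, for otherwise all shorter chords of $\overline D \cap \Gamma$ would be flat.
Hence $F(q') \cap I = \emptyset$ for some $q' \in D$.

The set $F(q')$ cannot enter $X_\tau$, where $u_\tau$ is strictly convex by \cite{C1}.
So $F(q') \subset \overline D\setminus I$.
Being bounded, it is the convex hull of its points in $\overline X_\tau$.
It therefore contains two points of $\Gamma$ strictly between the endpoints of $I$.
This contradicts the choice of $I$.

\step{3}{Conclusion}

Let $I$ be a flat chord whose projection has small length $s$, and let $\ell$ be the supporting plane along $I$.
The arc cut off by $I$ lies within horizontal distance $C_0s^2$ of $I$.
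Put $d := 4C_0s^2$ and $\Pi := I + [0,d]\times\{0\}$.
Then $\frac12\Pi$ and the two horizontal sides of $\Pi$ lie in $\overline X_\tau$.

If $\nabla u_\tau \in C^{0,\beta}(\overline X_\tau)$, then $u_\tau - \ell \leq Cd^{1+\beta}$ at the vertices of $\Pi$, and so on all of $\Pi$ by convexity.
By \eqref{eqn: area}, $s^3 \leq Cs^{2+2\beta}$.
Letting $s \to 0$, we conclude that $\beta \leq 1/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} E. Andriyanova and S. Chen,
{\em Boundary $C^{1,\alpha}$ regularity of potential functions in optimal transportation with quadratic cost},
Anal. PDE {\bf 9} (2016), 1483--1496.

\bibitem{B} Y. Brenier,
{\em Polar factorization and monotone rearrangement of vector-valued functions},
Comm. Pure Appl. Math. {\bf 44} (1991), 375--417.

\bibitem{C0} L. A. Caffarelli,
{\em A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity},
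Ann. of Math. (2) {\bf 131} (1990), 129--134.

\bibitem{C1} L. A. Caffarelli,
{\em The regularity of mappings with a convex potential},
J. Amer. Math. Soc. {\bf 5} (1992), 99--104.

\bibitem{C2} L. A. Caffarelli,
{\em Boundary regularity of maps with convex potentials},
Comm. Pure Appl. Math. {\bf 45} (1992), 1141--1151.

\bibitem{C3} L. A. Caffarelli,
{\em Boundary regularity of maps with convex potentials II},
Ann. of Math. (2) {\bf 144} (1996), 453--496.

\bibitem{CLW} S. Chen, J. Liu, and X.-J. Wang,
{\em Global regularity for the Monge--Amp\`ere equation with natural boundary condition},
Ann. of Math. (2) {\bf 194} (2021), 745--793.

\bibitem{CT} T. C. Collins and F. Tong,
{\em Boundary regularity of optimal transport maps on convex domains},
Acta Math., to appear, arXiv:2507.05395.

\bibitem{FL} A. Figalli and G. Loeper,
{\em $C^1$ regularity of solutions of the Monge--Amp\`ere equation for optimal transport in dimension two},
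Calc. Var. Partial Differential Equations {\bf 35} (2009), 537--550.

\bibitem{G} P. Guan,
{\em $C^2$ a priori estimates for degenerate Monge--Amp\`ere equations},
Duke Math. J. {\bf 86} (1997), 323--346.

\bibitem{GTW} P. Guan, N. S. Trudinger, and X.-J. Wang,
{\em On the Dirichlet problem for degenerate Monge--Amp\`ere equations},
Acta Math. {\bf 182} (1999), 87--104.

\bibitem{HL} S. Hu and Y. Li,
{\em Global $W^{2,1+\epsilon}$ regularity for potentials of optimal transport of non-convex planar domains},
arXiv:2601.16707.

\bibitem{J} Y. Jhaveri,
{\em On the (in)stability of the identity map in optimal transportation},
Calc. Var. Partial Differential Equations {\bf 58} (2019).

\bibitem{K} A. V. Kolesnikov,
{\em On Sobolev regularity of mass transport and transportation inequalities},
Theory Probab. Appl. {\bf 57} (2013), 243--264.

\bibitem{M} R. J. McCann,
{\em A convexity principle for interacting gases},
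Adv. Math. {\bf 128} (1997), 153--179.

\bibitem{MR} C. Mooney and A. Rakshit,
{\em Sobolev regularity for optimal transport maps of nonconvex planar domains},
SIAM J. Math. Anal. {\bf 56} (2024).

\bibitem{P} A. V. Pogorelov,
{\em The Minkowski Multidimensional Problem},
V. H. Winston \& Sons, Washington, D.C., 1978.

\bibitem{SY} O. Savin and H. Yu,
{\em Regularity of optimal transport between planar convex domains},
Duke Math. J. {\bf 169} (2020), 1305--1327.

\end{thebibliography}
\end{document}
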